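\documentclass{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\tmix}{T_{\textup{mix}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\let\epsilon=\varepsilon

\begin{document}

\title{On sampling and counting permutations within a budget}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $p$-value of a permutation test for correlation is the proportion of permutations whose cost, under a certain Monge matrix, lies within a budget. We ask whether this proportion, however small, can be estimated with small relative error in polynomial time, and we show that it can. More generally, for any fixed number of Monge matrices and budgets, the random transposition walk on the permutations that respect all the budgets has polynomial mixing time. The proof extends the mountain climbing construction of canonical paths, so that a bounded number of climbers can conserve any fixed number of linear quantities.
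\end{abstract}

\section{Introduction}\label{sec:intro}

Given paired observations $(u_i,v_i)$, $1\le i\le n$, Pitman's test~\cite{Pitman} rejects the hypothesis of independence when $\sum_i u_iv_i$ is large. Its $p$-value is the proportion of the $n!$ ways of re-pairing the data that give at least the observed value. If the data are replaced by their ranks, this is Spearman's test. Thus a basic computation in Statistics is a counting problem: how many perfect matchings of $K_{n,n}$ have cost at most a given budget? Drawing random permutations gives a useful estimate only after about $1/p$ draws, and $p$ may be as small as $1/n!$. To our knowledge, it has been open whether a polynomial time algorithm can guarantee small relative error, even for Spearman's statistic.

The cost matrices that arise here have the \emph{Monge} property. We study the set of permutations satisfying $d$ budget constraints, each given by a Monge matrix, and the walk on this set whose steps are transpositions. Two special cases of this walk are well known. Morris and Sinclair~\cite{MS} proved rapid mixing for the solutions of a fixed number of knapsack constraints. Dyer, Jerrum and M\"uller~\cite{DJM} proved it for the perfect matchings of a monotone graph, where the walk is the \emph{switch chain} of Diaconis, Graham and Holmes~\cite{DGH}. In the first case there are budgets, but the items do not otherwise interact. In the second the matching condition is nontrivial, but costs do not accumulate.

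We show that the walk mixes in polynomial time for every fixed $d$, and all choices of matrices and budgets. This gives a fully polynomial randomised approximation scheme (FPRAS) for the number of feasible permutations, and hence for the $p$-values above. The degree of our polynomial is $2^{O(d)}$, and is very large even for $d=1$. So the result settles the complexity of the problem, but does not give a practical running time.

Our starting point is the key idea of~\cite{DJM}. There an alternating cycle is unwound at two places at once, and the \emph{mountain climbing lemma}~\cite{GPY,Tucker} shows that the two places can be kept in the same row, provided they are allowed to retreat. Bhatnagar, Randall, Vazirani and Vigoda~\cite{BRVV} had earlier used this lemma to control the number of red edges in a matching, and Amanatidis and Kleer~\cite{AK} later used it for graphs with two degree classes. In each case the climbers conserve one quantity. We must conserve the row and $d$ costs simultaneously. Our main technical result, Lemma~\ref{lem:climb}, shows that a number of climbers depending only on $d$ can do this. It is proved in the Appendix.

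\subsection{Notation and definitions}\label{sec:notation}

Let $[n]=\{1,\ldots,n\}$, where $n\ge2$. We identify a permutation $\sigma$ of $[n]$ with the perfect matching of $K_{n,n}$ that joins \emph{column} $j$ to \emph{row} $\sigma(j)$. Its \emph{cost} under a real $n\times n$ matrix $c$ is $c(\sigma)=\sum_j c(\sigma(j),j)$. The matrix is \emph{Monge} if
\begin{equation}\label{eq:monge}
c(i,j)+c(i',j')\ \le\ c(i,j')+c(i',j)\qquad\text{whenever } i<i' \text{ and } j<j'.
\end{equation}
See~\cite{BKR} for a survey of such matrices. An \emph{instance} consists of Monge matrices $c_1,\ldots,c_d$ and \emph{budgets} $b_1,\ldots,b_d$. Its set of \emph{feasible} permutations is
\[
\Omega=\{\sigma : c_\ell(\sigma)\le b_\ell\ \text{ for all } \ell\in[d]\}.
\]
In algorithmic statements the data are rationals, written in binary. An FPRAS returns, with probability at least $3/4$, an estimate with relative error at most $\epsilon$, in time polynomial in the input size and $1/\epsilon$.

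\subsection{Computing $p$-values}\label{sec:pvalues}

If every $u_i$ is $0$ or $1$, Pitman's test is the two-sample test, and we must count subsets of given size whose sum passes a threshold. This is a knapsack problem. It is \#P-hard to solve exactly, but is accessible to the rounding and dynamic programming methods of~\cite{Dyer}. For general data those methods do not apply, since a partial permutation must remember which rows it has used. The exact methods that we know, such as~\cite{WB}, take exponential time. Analytic approximations, such as those discussed in~\cite{HBZO}, come without a worst-case bound on relative error.

Much more is known when the budget is replaced by a weight $e^{-\beta c(\sigma)}$. The algorithm of Jerrum, Sinclair and Vigoda~\cite{JSV} approximates the total weight for any $c$, and has recently been extended to nonbipartite graphs~\cite{OpenAI}. Zhong~\cite{Zhong} has analysed simpler chains for two particular Monge costs. These results do not address budgets. Indeed, we will see in Section~\ref{sec:limits} that the budgeted problem for arbitrary $c$ contains the problem of counting perfect matchings with exactly $k$ red edges. An FPRAS for that problem was given in~\cite{BRVV} for certain dense graphs, and we know of none in general.

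\subsection{The switch chain}\label{sec:chain}

To \emph{switch} columns $j$ and $j'$ of a permutation is to exchange the rows assigned to them. From a state $\sigma\in\Omega$, the chain takes the following step.

\medskip
\noindent\textbf{Switch chain with budgets}
\begin{enumerate}
\item With probability $1/2$, remain at $\sigma$.
\item Otherwise choose $j,j'\in[n]$ independently and uniformly, and let $\sigma^\dag$ be the result of switching them.
\item Move to $\sigma^\dag$ if $\sigma^\dag\in\Omega$, and remain at $\sigma$ if not.
\end{enumerate}
The chain is symmetric, so the uniform distribution on $\Omega$ is stationary. Each possible transition between distinct states has probability $n^{-2}$.

In Section~\ref{sec:monge} we show that the chain is ergodic, describe some classes of instances, and explain why our hypotheses are needed. Section~\ref{sec:analysis} bounds the mixing time and derives the approximation schemes. Section~\ref{sec:conclusions} lists some questions that remain.

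\section{Monge costs}\label{sec:monge}

\subsection{Ergodicity}

Let $K\subseteq[n]$ be a set of columns. To \emph{sort $\sigma$ on $K$} is to reassign the rows $\sigma(K)$ to the columns of $K$ in increasing order, leaving other columns alone.

\begin{lemma}\label{lem:sort}
A permutation can be sorted on $K$ by switches within $K$, none of which increases any Monge cost. Hence $\Omega\ne\emptyset$ if and only if the identity is feasible, and then the switch chain is ergodic.
\end{lemma}
\begin{proof}
While there are $j<j'$ in $K$ with $\sigma(j)>\sigma(j')$, switch them. By~\eqref{eq:monge}, no Monge cost increases. The number of inversions within $K$ decreases, so the process ends. Taking $K=[n]$ joins every feasible permutation to the identity within $\Omega$. The chain is aperiodic because of step~1.
\end{proof}

Submatrices of Monge matrices are Monge. So if we fix $\sigma(j)=i$, delete row $i$ and column $j$, and reduce each $b_\ell$ by $c_\ell(i,j)$, we obtain another instance. That is, the problem is \emph{self-reducible}.

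\subsection{Correlation statistics}\label{sec:corr}

Suppose $u_1\le\cdots\le u_n$ and $v_1\le\cdots\le v_n$. The matrix $c(i,j)=-u_iv_j$ is Monge, since~\eqref{eq:monge} reduces to $(u_{i'}-u_i)(v_{j'}-v_j)\ge0$. With budget $-t$, the feasible permutations are those with $\sum_j u_{\sigma(j)}v_j\ge t$. This covers the tests of Pitman and Spearman, with or without ties.

The matrix $f(u_i-v_j)$ is also Monge for every convex $f$. So $\Omega$ may be a ball in Spearman's footrule metric, or in any other $\ell_p$ metric on permutations with $1\le p<\infty$.

\subsection{Monotone graphs and knapsacks}\label{sec:special}

In a \emph{monotone graph}, row $i$ is adjacent to the columns in an interval $[\alpha_i,\beta_i]$, where both $\alpha_i$ and $\beta_i$ are nondecreasing in $i$. These graphs describe the admissible re-pairings of certain truncated data~\cite{DGH}.

\begin{lemma}\label{lem:special}
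The perfect matchings of a monotone graph are the feasible permutations of an instance with one budget. The solutions $x\in\{0,1\}^m$ of $d$ knapsack constraints with nonnegative weights correspond to the feasible permutations of an instance with $d+1$ budgets, with switches corresponding to changes of one coordinate.
\end{lemma}
\begin{proof}
For the first claim take $c(i,j)=\max(\alpha_i-j,0)+\max(j-\beta_i,0)$, with budget $0$. Both terms have the form $f(u_i-v_j)$ with $f$ convex.

For the second, take $n=2m$ and restrict to the monotone graph consisting of $m$ diagonal $2\times2$ blocks. Let $x_k=1$ if $\sigma$ transposes the $k$th block. Then $\sum_kw_kx_k=c(\sigma)$, where $c(i,j)$ is the sum of the $w_k$ for which $i\ge2k$ and $j\le2k-1$. This is a sum of matrices of the form $-u_iv_j$, with $u$ and $v$ nondecreasing, so it is Monge.
\end{proof}

Our theorem therefore contains the rapid mixing statements of~\cite{DJM} and~\cite{MS}, though with much worse exponents.

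\subsection{Limitations}\label{sec:limits}

Approximation is necessary. Counting perfect matchings exactly is \#P-complete for monotone graphs~\cite{LM}, so the problem is hard even for $d=1$. It is also necessary to bound $d$. Knapsack constraints $x_k+x_{k'}\le1$ define the independent sets of an arbitrary graph, and there is no FPRAS for counting these unless $\mathrm{NP}=\mathrm{RP}$~\cite{DFJ}.

Without the Monge property, the chain need not be ergodic. If $c$ is the $3\times3$ identity matrix and $b=0$, there are two feasible permutations and no switch joins them.

Moreover, the counting problem then includes that of~\cite{BRVV}. Let $z_j$ be the number of perfect matchings with $j$ red edges in a given bipartite graph on $2n$ vertices. Replace each red edge by a gadget simulating an integer weight $\Lambda\ge n!/\epsilon$, as in~\cite{JSV}. Charge $1$ for using a gadget, $k+1$ for using a non-edge, and nothing otherwise. The number of permutations of cost at most $k$ is $\sum_{j\le k}\Lambda^jz_j$. Dividing by $\Lambda^k$ gives the integer $z_k$ with additive error at most $\epsilon$.

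\section{Analysis of the switch chain}\label{sec:analysis}

The \emph{mixing time} $\tmix(\epsilon)$ is the least number of steps after which the chain is within total variation distance $\epsilon$ of uniform, from every starting state. We will bound it by a polynomial in $n$ and $\ln\epsilon^{-1}$, independently of the entries of the matrices.

\subsection{Canonical paths}\label{sec:paths}

We use the method of Jerrum and Sinclair~\cite{JS}. For each pair $X,Y\in\Omega$ we choose a path of transitions from $X$ to $Y$, and show that no transition lies on too many paths. The following is Sinclair's bound~\cite{Sinclair}, specialised to the uniform distribution.

\begin{lemma}\label{lem:sinclair}
Consider a symmetric chain on $\Omega$ with loop probabilities at least $1/2$, and all nonzero transition probabilities at least $p$. Suppose every ordered pair of states is joined by a path of length at most $\lambda$, and each transition is used by at most $B|\Omega|$ of these paths. Then
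\[
\tmix(\epsilon)\le \lambda Bp^{-1}\big(\ln|\Omega|+\ln\epsilon^{-1}\big).
\]
\end{lemma}

As usual, we bound $B$ by an \emph{encoding}. A state $Z$ on the path from $X$ to $Y$ will take nearly every edge from $X$ or $Y$. The edges of $X$ and $Y$ that it omits will nearly form a second permutation $W$, and we will recover $X$ and $Y$ from $Z$, $W$ and a little more information. For this to work, both $Z$ and $W$ must be feasible. If $X$ and $Y$ exhaust their budgets, there is no room for the costs to wander in either direction. We will therefore keep the vector of costs of $Z$ below a point on the line segment between those of $X$ and $Y$, and do the same for $W$.

\subsection{Construction of canonical paths}\label{sec:construct}

We first state the climbing lemma. A \emph{range} is an interval $\Gamma=[0,L]$, divided into finitely many consecutive closed intervals called \emph{blocks}. Each block carries a continuous piecewise linear \emph{height} function $y$, which takes the same value at its two ends. Heights in different blocks are unrelated.

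A \emph{region} is a finite union of subintervals of $\Gamma$, where we ignore differences of finitely many points. A \emph{cut} of a region $S$ is a point of $(0,L)$ at which its indicator function jumps, and $\partial S$ is the set of cuts. The distance between two regions is the length $|S\oplus S'|$ of their symmetric difference. A \emph{load} is a signed measure $\mu(S)=\int_Sf(t)\,dt$, with $f$ bounded and measurable.

A region $S$ is \emph{level} if
\begin{equation}\label{eq:level}
\int_{S\cap I}g(y(t))\,y'(t)\,dt=0\qquad\text{for every block $I$ and every continuous function $g$.}
\end{equation}
Evaluating the integral by an antiderivative of $g$, or by substituting $h=y(t)$, shows that this is equivalent to each of the following, for every block $I$.
\begin{enumerate}
\item[L1] The left endpoints of the intervals making up $S\cap I$ have the same multiset of heights as their right endpoints.
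\item[L2] For almost every $h$, the function $y$ crosses height $h$ within $S\cap I$ as often upwards as downwards.
\end{enumerate}
The whole range is level, and hence so is the complement of a level region. One may picture a climber at each cut, with L1 saying that the climbers stand in pairs at equal heights.

\begin{lemma}\label{lem:climb}
Let $\mu_1,\ldots,\mu_d$ be loads on a range $\Gamma$, and let $\eta>0$. There is a sequence of level regions $\emptyset=S_0,S_1,\ldots,S_T=\Gamma$ such that, for each $t$,
\begin{enumerate}
\item[(i)] $S_t$ has at most $C_d=4\cdot10^{3d}$ cuts;
\item[(ii)] $|S_{t-1}\oplus S_t|<\eta$, if $t\ge1$;
\item[(iii)] there is $\theta_t\in[0,1]$ with $\mu_\ell(S_t)=\theta_t\,\mu_\ell(\Gamma)$ for all $\ell\in[d]$.
\end{enumerate}
\end{lemma}

The case $d=0$ is essentially the lemma used in~\cite{DJM}. If we ignore heights, the existence of a single region with few cuts satisfying (iii), for a prescribed $\theta$, is a theorem of Stromquist and Woodall~\cite{SW}. That theorem was used in~\cite{GRSZ} to split alternating cycles under several budgets. For canonical paths, we need such regions to be joined up, and also to be level. Neither $S_t$ nor $\theta_t$ will be monotone in $t$.

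Now fix distinct $X,Y\in\Omega$. To each column $j$ with $X(j)\ne Y(j)$ associate a \emph{slope}: a closed interval of length $|Y(j)-X(j)|$, along which $y$ moves at unit speed from $X(j)$ to $Y(j)$. The \emph{successor} of $j$ is the column $j'$ with $X(j')=Y(j)$. The cycles of the successor map correspond to the alternating cycles of $X\oplus Y$. For each cycle, lay its slopes end to end, starting from its least column, to form a block. Arrange the blocks in order of their least columns. This defines a range $\Gamma$.

For a cost matrix $c$, extend $c(h,j)$ to real $h\in[1,n]$ by linear interpolation. Let $\mu_c$ be the load with density $\frac{d}{dt}c(y(t),j)$ on the slope of $j$. Then
\begin{equation}\label{eq:total}
\mu_c(\Gamma)=c(Y)-c(X).
\end{equation}

We next round a region $S$ to a permutation. Let $K(S)$ consist of the columns whose slopes contain a cut of $S$, together with the first column of every block that has a cut in its interior. Then $|K(S)|\le3|\partial S|$ and $K(\Gamma\setminus S)=K(S)$. Let $K$ be any set of columns containing $K(S)$. The slope of a column outside $K$ lies either wholly inside $S$ or wholly outside, and we call the column \emph{on} or \emph{off} accordingly. Define $Z(S,K)$ as follows. A column $j\notin K$ receives row $Y(j)$ if it is on, and row $X(j)$ if it is off or has no slope. The unused rows are given to the columns of $K$ in increasing order.

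\begin{lemma}\label{lem:round}
$Z(S,K)$ is a permutation. If $S$ is level and $c$ is Monge, then
\[
c\big(Z(S,K)\big)\ \le\ c(X)+\mu_c(S).
\]
\end{lemma}
\begin{proof}
Suppose two columns outside $K$ receive the same row. Then one of them, $j$, is on, and the other, $j'$, is its successor and is off. If the slope of $j'$ directly follows that of $j$, their common endpoint is a cut. Otherwise $j'$ is the first column of a block, and that block has a cut in its interior. In both cases $j'\in K$, a contradiction. So $Z=Z(S,K)$ is a permutation.

For non-integer $h\in(1,n)$, let $\Delta(h,j)=c(\lceil h\rceil,j)-c(\lfloor h\rfloor,j)$. By~\eqref{eq:monge}, this is nonincreasing in $j$. For a set $A$ of columns, write $\Delta(h,A)=\sum_{j\in A}\Delta(h,j)$. For a permutation $\sigma$, let $B_\sigma(h)=\{j:\sigma(j)<h\}$. This set has $\lfloor h\rfloor$ elements, and
\begin{equation}\label{eq:layers}
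c(\sigma)=\sum_jc(n,j)-\int_1^n\Delta\big(h,B_\sigma(h)\big)\,dh .
\end{equation}
Form $A(h)$ from $B_X(h)$ by deleting each column whose slope crosses height $h$ upwards at a point of $S$, and inserting each column whose slope crosses it downwards at a point of $S$. By~\eqref{eq:layers} and the definition of $\mu_c$,
\begin{equation}\label{eq:layersS}
c(X)+\mu_c(S)=\sum_jc(n,j)-\int_1^n\Delta\big(h,A(h)\big)\,dh .
\end{equation}
For almost every $h$, property L2 gives $|A(h)|=\lfloor h\rfloor=|B_Z(h)|$. The sets $A(h)$ and $B_Z(h)$ agree outside $K$, so they contain equally many columns of $K$. Since $Z$ is sorted on $K$, those in $B_Z(h)$ are the least columns of $K$. Hence $\Delta(h,B_Z(h))\ge\Delta(h,A(h))$. Comparing~\eqref{eq:layers} for $\sigma=Z$ with~\eqref{eq:layersS} completes the proof.
\end{proof}

Apply Lemma~\ref{lem:climb} to the loads $\mu_{c_1},\ldots,\mu_{c_d}$, with $\eta=1$, and fix one resulting sequence for each pair $X,Y$. For every $K\supseteq K(S_t)$, Lemma~\ref{lem:round} and~\eqref{eq:total} give
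\begin{equation}\label{eq:feasible}
\begin{aligned}
c_\ell\big(Z(S_t,K)\big)&\le(1-\theta_t)\,c_\ell(X)+\theta_t\,c_\ell(Y)\le b_\ell,\\
c_\ell\big(Z(\Gamma\setminus S_t,K)\big)&\le\theta_t\,c_\ell(X)+(1-\theta_t)\,c_\ell(Y)\le b_\ell .
\end{aligned}
\end{equation}
So both permutations are feasible.

Let $Z_t=Z(S_t,K(S_t))$, so that $Z_0=X$ and $Z_T=Y$. Let $K_t=K(S_{t-1})\cup K(S_t)$, which has at most $r=6C_d$ elements. Every slope has length at least $1$, and $|S_{t-1}\oplus S_t|<1$. Therefore a column outside $K_t$ is on for $S_{t-1}$ exactly when it is on for $S_t$. It follows that sorting $Z_{t-1}$ on $K_t$ and sorting $Z_t$ on $K_t$ give the same permutation, $Z(S_t,K_t)$.

We pass from $Z_{t-1}$ to $Z_t$ by performing the first sort and then reversing the second. By Lemma~\ref{lem:sort}, every state visited is feasible. The canonical path from $X$ to $Y$ is the concatenation of these walks, with any loops erased.

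\subsection{Encoding and congestion}\label{sec:encoding}

Let $N=2^{r+1}(n+1)^{3r}$.

\begin{lemma}\label{lem:encode}
Each canonical path has at most $N$ states, and each state lies on at most $N|\Omega|$ canonical paths.
\end{lemma}
\begin{proof}
Let $Z$ be a state on the path from $X$ to $Y$. By construction there is $t\ge1$ such that, with $S=S_t$ and $K=K_t$, the state $Z$ agrees with $Z(S,K)$ outside $K$. There are at most $(n+1)^r$ possibilities for $K$.

The slopes of the columns outside $K$ form at most $r+1$ runs of consecutive slopes in $\Gamma$. A run contains no cut, so it is wholly on or wholly off. Given $X$ and $Y$, the state $Z$ is therefore determined by $K$, the values of $Z$ on $K$, and one bit for each run. This proves the first claim.

For the second, take as encoding $W=Z(\Gamma\setminus S,K)$, which lies in $\Omega$ by~\eqref{eq:feasible}. Suppose we know $Z$, $W$, the set $K$, and the values of $X$ and $Y$ on $K$. For $j\notin K$ we have $\{X(j),Y(j)\}=\{Z(j),W(j)\}$. So we know the edges of $X\cup Y$, and hence the common edges, the alternating cycles, and the order of their blocks.

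It remains to decide which half of each cycle belongs to $X$. If the cycle contains a column of $K$, we know one of its $X$-edges, which suffices. The blocks of the other cycles contain no cuts, and form at most $r+1$ runs of consecutive blocks. Throughout each run $Z$ agrees with $X$, or agrees with $Y$. So $r+1$ further bits determine $X$ and $Y$. The number of pairs $X,Y$ is thus at most $|\Omega|\,(n+1)^r\,n^{2r}\,2^{r+1}\le N|\Omega|$.
\end{proof}

We can now apply Lemma~\ref{lem:sinclair} with $\lambda=B=N$ and $p=n^{-2}$. Since $N\le n^{7r+1}$ and $|\Omega|\le n!$, we obtain our main result.

\begin{theorem}\label{thm:main}
For any $d$ Monge matrices and budgets with $\Omega\ne\emptyset$, the switch chain on $\Omega$ has mixing time
\[
\tmix(\epsilon)\le n^{14r+4}\big(n\ln n+\ln\epsilon^{-1}\big),\qquad\text{where } r=24\cdot10^{3d}.
\]
\end{theorem}

By Lemma~\ref{lem:sort} we can decide whether $\Omega$ is empty, and otherwise start the chain at the identity. Each step needs only rational arithmetic. So Theorem~\ref{thm:main} gives a polynomial time almost uniform sampler. For a self-reducible problem, such a sampler yields an FPRAS, by the theorem of Jerrum, Valiant and Vazirani~\cite{JVV}.

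\begin{theorem}\label{thm:fpras}
For each fixed $d$, there is an FPRAS for the number of permutations satisfying $d$ Monge budget constraints.
\end{theorem}

\begin{corollary}\label{cor:pvalue}
Let $u_1\le\cdots\le u_n$, $v_1\le\cdots\le v_n$ and $t$ be rational, and let $R(\sigma)=\sum_ju_{\sigma(j)}v_j$. For a uniformly random permutation, there is an FPRAS for each of
\[
\Pr(R\ge t),\qquad \Pr(R\le t),\qquad \Pr\big(|R-\mathbb{E}R|\ge t\big).
\]
There is also an FPRAS for $\Pr(R\ge t)$ when $\sigma$ is a uniformly random perfect matching of a monotone graph with these orderings of the rows and columns.
\end{corollary}
\begin{proof}
The first probability is $|\Omega|/n!$ for the instance of Section~\ref{sec:corr}. For the second, negate the $v_j$ and reverse their order. For $t>0$ the third is the sum of two disjoint tails, and otherwise it is $1$. By Lemma~\ref{lem:special}, the last is the ratio of a count with two budgets to a count with one.
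\end{proof}

\section{Conclusions}\label{sec:conclusions}

The obvious remaining question is the true mixing time. We have made no attempt to optimise constants, but our induction multiplies the number of cuts by a constant for each new budget. For a single value of $\theta$, and no heights, $O(d)$ cuts are enough~\cite{SW}. If Lemma~\ref{lem:climb} holds with $O(d)$ cuts, Section~\ref{sec:analysis} would give mixing time $n^{O(d)}$. For statistical use, a bound of low degree for $d=1$ would be more valuable, and would probably need a different method.

Our proof requires all the matrices to be Monge for the same orderings of the rows and columns. So, for truncated data, Corollary~\ref{cor:pvalue} covers only the upper tail. Nor does the proof say anything about arbitrary costs. A deterministic polynomial time algorithm has recently been given for deciding whether a bipartite graph has a perfect matching with exactly $k$ red edges~\cite{Du}. We do not know whether these matchings can be counted approximately.

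\appendix
\section*{APPENDIX}

\section{Proof of Lemma~\ref{lem:climb}}

We impose the loads one at a time. To impose a new load $\Phi$, we divide the range into a part where $\Phi$ is large and positive, and a part where it is large and negative. If each part could be filled without $\Phi$ leaving the interval between its initial and final values, the classical lemma would synchronise the two. A suitable choice of the parts makes any overshoot small. We then absorb the overshoot using a reserve, which is built up from smaller and smaller regions, only two of which are in use at any time.

\subsection{Two climbers}

It is convenient to work with connected sets instead of paths. A \emph{continuum} is a nonempty compact connected metric space. An \emph{$\eta$-chain} is a finite sequence of points in which consecutive points are at distance less than $\eta$. We use two standard facts~\cite{Nadler}.
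\begin{enumerate}
\item[C1] Any two points of a continuum are joined by an $\eta$-chain in it, for every $\eta>0$.
\item[C2] Suppose we are given a $(1/m)$-chain in a fixed compact metric space, for each $m\ge1$. Then some subsequence of these chains converges, in the Hausdorff metric, to a continuum.
\end{enumerate}

The regions with at most a given number of cuts form a compact metric space, on which all loads are continuous. For fixed $Q$, the number $|\partial S\setminus\partial Q|$ is lower semicontinuous in $S$, since each cut of a limit region is a limit of cuts. So weak inequalities on loads, upper bounds on $|\partial S\setminus\partial Q|$, and the condition $S\subseteq Q$ all survive passage to a limit.

The discrete mountain climbing lemma (see~\cite{GPY,Tucker} or~\cite[Appendix]{DJM}) concerns two polygonal profiles that start at height $0$ and end at height $V$, with all other nodes at distinct heights in $(0,V)$. It states that two climbers, one on each profile, can move continuously from start to end while remaining at equal heights. We need the following form.

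\begin{lemma}\label{lem:two}
For $i=1,2$, let $\cK_i$ be a continuum, and let $f_i:\cK_i\to[0,V]$ be continuous, with $f_i(a_i)=0$ and $f_i(e_i)=V$. Then $(a_1,a_2)$ and $(e_1,e_2)$ lie in a continuum of pairs $(x_1,x_2)\in\cK_1\times\cK_2$ with $f_1(x_1)=f_2(x_2)$.
\end{lemma}
\begin{proof}
If $V=0$, take the whole product. Otherwise, take a $(1/m)$-chain from $a_i$ to $e_i$ in $\cK_i$, and interpolate the values of $f_i$ along it to get a polygonal profile. Perturb the heights of the interior nodes by less than $1/m$, so that the discrete lemma applies. As the climbers move, record the pair of nodes that they last visited. This gives a $(1/m)$-chain in $\cK_1\times\cK_2$, with the maximum metric, from $(a_1,a_2)$ to $(e_1,e_2)$. By uniform continuity, the largest value of $|f_1(x_1)-f_2(x_2)|$ on this chain tends to $0$ as $m\to\infty$. Now apply C2.
\end{proof}

\subsection{Sweeps}

A \emph{class} $\cA$ is the set of all regions on which some given family of loads vanishes. It is closed under disjoint unions, differences of nested regions, and limits. By~\eqref{eq:level}, the level regions form a class.

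If $J\subseteq Q$, the points of $\partial J\setminus\partial Q$ are the \emph{new cuts of $J$ in $Q$}. Note that $Q\setminus J$ has the same new cuts in $Q$ as $J$ has. If $J\subseteq Q\subseteq Q'$, each new cut of $J$ in $Q'$ is a new cut of $J$ in $Q$ or of $Q$ in $Q'$. Also, every cut of a union or difference of two regions is a cut of one of them.

A \emph{$C$-sweep} of $Q\in\cA$ is a continuum of regions in $\cA$ that contains $\emptyset$ and $Q$, and whose members are subsets of $Q$ with at most $C$ new cuts in $Q$. The class is \emph{$C$-sweepable} if all its members have $C$-sweeps.

\begin{lemma}\label{lem:base}
The class of level regions is $4$-sweepable.
\end{lemma}
\begin{proof}
Let $Q$ be level, and let $I$ be a block. By L1, we can glue the right endpoints of the intervals of $Q\cap I$ to their left endpoints, matching equal heights. This assembles the intervals into circles, on each of which the height is continuous. We fill the circles one at a time, taking the blocks from left to right.

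On a given circle, choose distinct points $a$ and $e$ of least and greatest height. They divide it into two arcs. By Lemma~\ref{lem:two}, there is a continuum of pairs $(x_1,x_2)$, one point on each arc and at equal heights, containing $(a,a)$ and $(e,e)$. For each pair, take the portion of the circle between $x_1$ and $x_2$ that passes through $a$, together with all circles already filled. This region depends continuously on the pair. It is level, because the integral~\eqref{eq:level} telescopes along the circle. Its new cuts in $Q$ are among $x_1$, $x_2$ and the two ends of $I$. The continuum for each circle meets that for the next, so their union is a $4$-sweep.
\end{proof}

\subsection{Optimal regions}

Throughout this subsection and the next, $\cA$ is a $C$-sweepable class, $P\in\cA$ is fixed, and $\phi$ is a load. A region is \emph{admissible} if it lies in $\cA$ and is contained in $P$. Write $k(S)=|\partial S\setminus\partial P|$.

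Applying the intermediate value theorem to a sweep shows that we can \emph{halve} an admissible region $S$ with respect to any load. That is, we can partition $S$ into two admissible regions of equal load, each with at most $C$ new cuts in $S$.

The \emph{score} of an admissible region $S$ is
\[
\phi(S)\,2^{-k(S)/(50C)}.
\]
For admissible $Q$, let $\Psi(Q)\ge0$ be the supremum of the scores of its admissible subsets. Suppose $\Psi(Q)>0$. As $\phi$ is bounded, regions whose score is near the supremum have boundedly many cuts. So, by compactness and semicontinuity, the supremum is attained. We call a region attaining it \emph{optimal in $Q$}. The proof of part (a) below borrows from~\cite{SW} the device of halving a set to reduce its number of cuts.

\begin{lemma}\label{lem:optimal}
Let $S$ be optimal in $Q$. Then
\begin{enumerate}
\item[(a)] $k(S)\le104C$, and hence $\Psi(Q)\le\phi(S)\le4.3\,\Psi(Q)$;
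\item[(b)] if $S'\subseteq Q$ is admissible and $k(S')\le k(S)+2C$, then $\phi(S')\le\frac{36}{35}\phi(S)$;
\item[(c)] if $J\subseteq S$ is admissible, with at most $2C$ new cuts in $S$, then $\phi(J)\ge-\frac1{35}\phi(S)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $k=k(S)$. For each $x\in\partial S\setminus\partial P$, choose a short interval $U_x\subseteq S$ with endpoint $x$, so that these intervals are disjoint. Halve $S$ with respect to a load that spreads unit mass uniformly over each $U_x$, and let $J$ be either half. Then $J$ contains at most $k/2$ of the $U_x$, and has a cut inside at most $C$ others. Only for these intervals can $x$ be a cut of $J$. Adding the new cuts gives $k(J)\le k/2+2C$.

One of the two halves has $\phi(J)\ge\phi(S)/2$, and its score is at most that of $S$. Hence $k\le50C+k/2+2C$, that is, $k\le104C$. Since $2^{104/50}<4.3$, this proves (a). Part (b) follows by comparing scores, since $2^{2/50}<36/35$. For (c), take $S'=S\setminus J$ in (b).
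\end{proof}

\subsection{Building a reserve}

\begin{lemma}\label{lem:reserve}
Let $Q$ be admissible, and let $0<\delta\le\Psi(Q)/2$. There is a continuum of admissible subsets of $Q$, all with $k\le211C$ and $0\le\phi\le\delta$, that contains $\emptyset$ and a region $E$ with $\phi(E)=\delta$.
\end{lemma}
\begin{proof}
Let $Q_0=Q$. Given $Q_i$ with $\Psi_i=\Psi(Q_i)>0$, let $H_i$ be optimal in $Q_i$. Halve $H_i$ with respect to $\phi$, and call the halves $T_i$ and $Q_{i+1}$. The score of $Q_{i+1}$ is at least $2^{-1-1/50}\,\Psi_i$, so
\[
0.49\,\Psi_i\le\Psi_{i+1}\le\Psi_i ,
\]
and the construction continues indefinitely. The regions $T_i$ are pairwise disjoint, and satisfy $\phi(T_i)\ge\Psi_i/2$ and $k(T_i)\le105C$.

Let $\cS_i$ be a $C$-sweep of $T_i$. Each $J\in\cS_i$ has at most $2C$ new cuts in $H_i$. So Lemma~\ref{lem:optimal} gives
\[
k(J)\le106C,\qquad\phi(J)\ge-\tfrac{4.3}{35}\,\Psi_i\ge-\Psi_i/8 .
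\]
Now $\phi(T_{i+1})\ge\Psi_{i+1}/2\ge\Psi_i/8$, and $\phi(T_i)\ge\Psi_i/2\ge\Psi_{i+1}/8$. Thus either of $T_i$, $T_{i+1}$ compensates for the sweep of the other. The continuum
\[
\{T_{i+1}\cup J:J\in\cS_i\}\ \cup\ \{T_i\cup J:J\in\cS_{i+1}\}
\]
contains $T_i$ and $T_{i+1}$, and all its members have $\phi\ge0$ and $k\le211C$.

The union of these continua over all $i$ is connected. Its closure is a continuum satisfying the same bounds. The closure contains $\emptyset$, because the $T_i$ are disjoint and so their lengths tend to $0$. It also contains $T_0$, and $\phi(T_0)\ge\delta$.

Finally, take a $(1/m)$-chain from $\emptyset$ to $T_0$ in this closure, and stop it at its first member with $\phi\ge\delta$. By C2, a subsequence of the stopped chains converges to a continuum. By uniform continuity of $\phi$, the maximum of $\phi$ on this continuum is exactly $\delta$.
\end{proof}

\subsection{Adding a constraint}

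\begin{lemma}\label{lem:step}
If $\cA$ is $C$-sweepable and $\Phi$ is a load, then the class $\cA'=\{S\in\cA:\Phi(S)=0\}$ is $1000C$-sweepable.
\end{lemma}
\begin{proof}
Fix $P\in\cA'$, and define admissible regions and $k$ from $\cA$ and $P$, as above. Suppose first that no admissible region has $\Phi>0$. Taking complements in $P$, none has $\Phi<0$ either, so a $C$-sweep of $P$ in $\cA$ will do.

Otherwise, let $S$ be optimal in $P$ for the load $\Phi$. Put $V=\Phi(S)>0$ and $\delta=V/35$. Let $(A,\phi)$ be either $(S,\Phi)$ or $(P\setminus S,-\Phi)$. In both cases $\phi(A)=V$ and $k(A)=k(S)\le104C$. Moreover,
\begin{equation}\label{eq:dip}
\phi(J)\ge-\delta\quad\text{for every admissible $J\subseteq A$ with at most $2C$ new cuts in $A$.}
\end{equation}
In the first case this is Lemma~\ref{lem:optimal}(c). In the second, $k(S\cup J)\le k(S)+2C$, so Lemma~\ref{lem:optimal}(b) gives $\Phi(J)\le\delta$.

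We claim that there is a continuum $\cF_A$ of admissible subsets of $A$, containing $\emptyset$ and $A$, on which
\[
0\le\phi\le V\qquad\text{and}\qquad k\le421C .
\]
Halve $A$ with respect to $\phi$, giving $A_1$ and $A_2$. For the load $\phi$, the score of $A_1$ is at least $2^{-105/50}\,V/2\ge V/9$. So Lemma~\ref{lem:reserve} applies with $Q=A_1$, and gives a continuum $\cL$ containing $\emptyset$ and a region $E$ with $\phi(E)=\delta$.

Let $\cS$ be a $C$-sweep of $A_2$. For $J\in\cS$ we have $k(J)\le106C$. Applying~\eqref{eq:dip} to $J$ and to $A_2\setminus J$ gives $-\delta\le\phi(J)\le V/2+\delta$. We now build the reserve, sweep $A_2$, and remove the reserve again. That is, we form the continuum
\[
\cL\ \cup\ \{E\cup J:J\in\cS\}\ \cup\ \{J\cup A_2:J\in\cL\}.
\]
It contains $\emptyset$ and $A_2$, and its members satisfy $0\le\phi\le V/2+2\delta\le V$ and $k\le317C$.

Exchanging $A_1$ and $A_2$ gives a similar continuum containing $\emptyset$ and $A_1$. The complements in $A$ of its members form a continuum containing $A$ and $A_2$, on which $0\le\phi\le V$ and $k\le317C+104C=421C$. This meets the first continuum at $A_2$, and their union is the required $\cF_A$.

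Finally, apply Lemma~\ref{lem:two} to $\Phi$ on $\cF_S$ and $-\Phi$ on $\cF_{P\setminus S}$. We obtain a continuum of pairs $(J,J')$ with $\Phi(J)+\Phi(J')=0$, containing $(\emptyset,\emptyset)$ and $(S,P\setminus S)$. The disjoint unions $J\cup J'$ lie in $\cA'$, and have at most $842C$ new cuts in $P$. They form the required sweep.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:climb}]
Extend $\Gamma$ to a range $\Gamma^+$ by appending a block $I=[L,L+1]$ of constant height. Extend each $\mu_\ell$ by giving it density $-\mu_\ell(\Gamma)$ on $I$. By Lemma~\ref{lem:base} and $d$ applications of Lemma~\ref{lem:step}, the class of level regions of $\Gamma^+$ on which all the $\mu_\ell$ vanish is $C_d$-sweepable.

This class contains $\Gamma^+$, which has no cuts. By C1, there is an $\eta$-chain $S^+_0,\ldots,S^+_T$ from $\emptyset$ to $\Gamma^+$ in its sweep. Let $S_t=S^+_t\cap\Gamma$, and let $\theta_t$ be the length of $S^+_t\cap I$. Each $S_t$ is level, and (i) and (ii) are immediate. Property (iii) is the equation $\mu_\ell(S^+_t)=0$.
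\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} G.~Amanatidis and P.~Kleer. Rapid mixing of the switch Markov chain for strongly stable degree sequences and 2-class joint degree matrices. In \emph{Proc.\ 30th SODA}, 2019.

\bibitem{BRVV} N.~Bhatnagar, D.~Randall, V.~Vazirani and E.~Vigoda. Random bichromatic matchings. \emph{Algorithmica} 50 (2008), 418--445.

\bibitem{BKR} R.~Burkard, B.~Klinz and R.~Rudolf. Perspectives of Monge properties in optimization. \emph{Discrete Appl.\ Math.} 70 (1996), 95--161.

\bibitem{DGH} P.~Diaconis, R.~Graham and S.~Holmes. Statistical problems involving permutations with restricted positions. In \emph{State of the Art in Probability and Statistics}, IMS Lecture Notes 36 (2001), 195--222.

\bibitem{Du} Y.~Du. Bipartite exact matching in P. arXiv:2604.01571, 2026.

\bibitem{Dyer} M.~Dyer. Approximate counting by dynamic programming. In \emph{Proc.\ 35th STOC}, 2003.

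\bibitem{DFJ} M.~Dyer, A.~Frieze and M.~Jerrum. On counting independent sets in sparse graphs. \emph{SIAM J.\ Comput.} 31 (2002), 1527--1541.

\bibitem{DJM} M.~Dyer, M.~Jerrum and H.~M\"uller. On the switch Markov chain for perfect matchings. \emph{J.\ ACM} 64 (2017), Article 12.

\bibitem{GPY} J.~Goodman, J.~Pach and C.~Yap. Mountain climbing, ladder moving, and the ring-width of a polygon. \emph{Amer.\ Math.\ Monthly} 96 (1989), 494--510.

\bibitem{GRSZ} F.~Grandoni, R.~Ravi, M.~Singh and R.~Zenklusen. New approaches to multi-objective optimization. \emph{Math.\ Program.} 146 (2014), 525--554.

\bibitem{HBZO} H.~He, K.~Basu, Q.~Zhao and A.~Owen. Permutation $p$-value approximation via generalized Stolarsky invariance. \emph{Ann.\ Statist.} 47 (2019), 583--611.

\bibitem{JS} M.~Jerrum and A.~Sinclair. Approximating the permanent. \emph{SIAM J.\ Comput.} 18 (1989), 1149--1178.

\bibitem{JSV} M.~Jerrum, A.~Sinclair and E.~Vigoda. A polynomial-time approximation algorithm for the permanent of a matrix with nonnegative entries. \emph{J.\ ACM} 51 (2004), 671--697.

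\bibitem{JVV} M.~Jerrum, L.~Valiant and V.~Vazirani. Random generation of combinatorial structures from a uniform distribution. \emph{Theoret.\ Comput.\ Sci.} 43 (1986), 169--188.

\bibitem{LM} C.~Liu and B.~Meng. Hidden circuits and exact counting in ordered graphs. arXiv:2609.18132, 2026.

\bibitem{MS} B.~Morris and A.~Sinclair. Random walks on truncated cubes and sampling 0-1 knapsack solutions. \emph{SIAM J.\ Comput.} 34 (2004), 195--226.

\bibitem{Nadler} S.~Nadler. \emph{Continuum Theory: An Introduction}. Marcel Dekker, 1992.

\bibitem{OpenAI} OpenAI. A fully polynomial randomized approximation scheme for perfect matchings in general graphs. Preprint, github.com/openai/math, 2026.

\bibitem{Pitman} E.~Pitman. Significance tests which may be applied to samples from any populations. II. The correlation coefficient test. \emph{Suppl.\ J.\ Roy.\ Statist.\ Soc.} 4 (1937), 225--232.

\bibitem{Sinclair} A.~Sinclair. Improved bounds for mixing rates of Markov chains and multicommodity flow. \emph{Combin.\ Probab.\ Comput.} 1 (1992), 351--370.

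\bibitem{SW} W.~Stromquist and D.~Woodall. Sets on which several measures agree. \emph{J.\ Math.\ Anal.\ Appl.} 108 (1985), 241--248.

\bibitem{Tucker} A.~Tucker. The parallel climbers puzzle. \emph{Math Horizons} 3 (1995), 22--24.

\bibitem{WB} M.~van de Wiel and A.~Di Bucchianico. Fast computation of the exact null distribution of Spearman's $\rho$ and Page's $L$ statistic for samples with and without ties. \emph{J.\ Statist.\ Plann.\ Inference} 92 (2001), 133--145.

\bibitem{Zhong} C.~Zhong. Mallows permutation models with $L^1$ and $L^2$ distances I: hit and run algorithms and mixing times. arXiv:2112.13456.

\end{thebibliography}

\end{document}
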